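\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{example}[definition]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\RP}{\mathsf{RP}}
\newcommand{\Learn}{\mathsf{Learn}}
\newcommand{\Par}{\mathsf{Par}}
\newcommand{\Form}{\mathsf{Form}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\agr}{\mathsf{agr}}
\newcommand{\cor}{\mathsf{cor}}
\newcommand{\rk}{\mathsf{rk}}
\newcommand{\Tr}{\mathsf{Tr}}
\newcommand{\ev}{\mathsf{ev}}
\newcommand{\Tab}{\mathsf{Tab}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
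\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}

\title{The Complexity of Approximating the Smallest\\ Consistent Formula, Circuit or Program}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the task of finding a short hypothesis consistent with a list of labelled examples. For finite automata, it is $\NP$-hard to approximate within any polynomial of the optimum. For Boolean formulas, circuits and programs, such bounds have rested on cryptographic assumptions, and the known $\NP$-hardness factors are subpolynomial in the size of the sample. We prove, for every $\eps>0$, that it is $\NP$-hard under randomized reductions to distinguish two kinds of samples with $n$ examples over $n$ variables: those consistent with a parity of $n^{\eps}$ variables, and those on which no hypothesis of $n^{1-\eps}$ bits does noticeably better than guessing. The hypotheses may be written in any fixed language. Hence, unless $\NP=\RP$, the smallest consistent formula, circuit or program cannot be approximated within any polynomial of the optimum, nor within $m^{1-\eps}$ on $m$ examples. The exponent is optimal. We also determine the finite sets of connectives for which this hardness holds.
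\end{abstract}

\section{Introduction}

A short rule that explains many observations tends to predict new ones. Blumer, Ehrenfeucht, Haussler and Warmuth~\cite{BEHW} made this principle into a method for learning. They asked for an efficient algorithm that, given $m$ labelled examples, returns a consistent hypothesis of size at most $\opt^{\kappa}m^{\beta}$. Here $\opt$ is the least possible size, and $\kappa$ and $\beta<1$ are constants. We call such an algorithm an \emph{Occam algorithm}.

For finite automata, Pitt and Warmuth~\cite{PW} showed that no polynomial in $\opt$ is achievable unless $\mathsf{P}=\NP$. For Boolean formulas and circuits, Kearns and Valiant~\cite{KV} excluded Occam algorithms under cryptographic assumptions. Obtaining the same conclusion from the hardness of $\NP$ has remained open. The obstacle is that a reduction must defeat every small formula, circuit or program, whatever it computes. For programs, even the $\NP$-hardness of exact minimization, asked by Ko~\cite{Ko}, was open until the work of Hirahara~\cite{Hir}. His inapproximability factor is subpolynomial.

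This paper settles the question, with the best possible exponent. The problem is the following. We are given $m$ examples in $\{0,1\}^n$, each with a binary label, and we are promised that a very sparse parity explains them. We must find some short explanation, in a language that we may choose freely in advance. Gaussian elimination gives an explanation of $n$ bits. We show that finding one of $n^{1-\eps}$ bits is $\NP$-hard, even if it only has to be right on $52\%$ of the examples.

\textbf{Table~\ref{tab:summary} lists the results.} The hardness theorem is proved in Section~\ref{sec:main}. Its proof resembles a reduction of Bordais, Neider and Roy~\cite{BNR} for temporal logic, in which linear equations become examples and short formulas become sparse solutions. We make that correspondence hold for all hypotheses. The proof does not use probabilistically checkable proofs.

In Section~\ref{sec:consequences}, we turn to specific languages. Call a finite set of connectives \emph{simple} if it consists of conjunctions and constants, or of disjunctions and constants, or of functions of at most one argument. Simple sets admit a logarithmic approximation. For every other set there is no Occam algorithm unless $\NP=\RP$, and the same is true for programs. If satisfiability has no randomized subexponential algorithm, the gap becomes exponential.

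\begin{table}[t]
\centering
\small
\begin{tabular}{|l|c|c|c|}
\hline
 & Earlier $\NP$- & \multicolumn{2}{c|}{Hard gap in this paper (with $m=n$)}\\ \cline{3-4}
Hypotheses & hardness factor & $\NP\neq\RP$ & no subexponential SAT\\ \hline
Parities & $n^{1-\eps}$~\cite{Song} & & \\ \cline{1-2}
Formulas, circuits & $m^{o(1)}$~\cite{ILO,Hir} & $n^{\eps}$ vs.\ $n^{1-\eps}$ & $(\log n)^{O(1)}$ vs.\ $n^{1-\eps}$\\ \cline{1-2}
Programs & $m^{o(1)}$~\cite{Hir} & & \\ \hline
\end{tabular}
\caption{Finding the smallest hypothesis consistent with $m$ examples over $n$ variables. Our bounds for formulas and circuits hold over every non-simple set of connectives.}
\label{tab:summary}
\end{table}

\paragraph{Related works.}
The closest result is that of Hirahara~\cite{Hir}. He separates linear functions with programs of size $s$ from arbitrary programs of size $s\cdot n^{o(1)}$, and also proves hardness for partial truth tables. We take from him the plan of hiding the label by secret sharing and masking the shares with a random key. Hirahara and Nanashima~\cite{HN} later obtained a nearly optimal factor in terms of another parameter, the advice complexity of sampling the examples. We know of no earlier $\NP$-hardness proof for a gap of $s$ against $s^{\kappa}$, for all $\kappa$, with general formulas, circuits or programs as hypotheses.

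Larger gaps are known for restricted hypotheses, such as DNF formulas~\cite{ABFKP}. For parities, the problem is syndrome decoding. A polynomial hardness factor for it was obtained by OpenAI~\cite{OAI} and raised to $n^{1-\eps}$ by Song~\cite{Song}. These theorems do not bound the size of non-linear hypotheses. Cavalar, de Rezende, Gray and Santhanam~\cite{CRGS} treat monotone circuits under the randomized exponential time hypothesis. Their factor is almost linear in the total length of the sample, whereas ours is almost its square root. On the other hand, we assume only $\NP\neq\RP$ and allow all circuits. Strong gaps are also known for oracle circuits~\cite{HIR}.

Ten Cate~\cite{tC} classifies sets of connectives by their learning complexity. He calls our Occam algorithms \emph{attribute-efficient}, keeping the plain name for bounds that may depend polynomially on $n$. His negative results on Occam algorithms are cryptographic, and he leaves the attribute-efficient case open for affine connectives. That case can also be deduced from~\cite{Song}. We obtain the whole attribute-efficient classification from $\NP\neq\RP$.

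\section{Definitions}

\paragraph{Complexity classes.}
We say that a promise problem is \emph{$\NP$-hard} if there is a randomized polynomial-time reduction from 3-SAT that always maps satisfiable formulas to positive instances, and maps unsatisfiable formulas to negative instances with probability at least $9/10$. A bounded-error polynomial-time algorithm for such a problem gives $\NP\subseteq\mathsf{BPP}$, and hence $\NP=\RP$.

\paragraph{Some notations.}
Logarithms are in base two, and $\{0,1\}$ is identified with $\F_2$. On a finite $\F_2$-vector space, every $\pm1$-valued function is a real linear combination of the characters $(-1)^{\alpha(\cdot)}$, where $\alpha$ ranges over the linear forms. The squares of the coefficients sum to one (Parseval's identity). We also use Hoeffding's inequality: the mean of $n$ independent $\{0,1\}$-valued variables exceeds its expectation by $\tau$ with probability at most $\exp(-2\tau^2n)$.

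\subsection{Samples and hypotheses}

\begin{definition}
A \emph{sample} $S$ over $n$ variables is a finite list of labelled examples $(w,y)\in\{0,1\}^n\times\{0,1\}$. The \emph{agreement} $\agr(g,S)$ of a function $g:\{0,1\}^n\to\{0,1\}$ is the fraction of the list on which $g(w)=y$. The function \emph{fits} $S$ if its agreement is $1$.
\end{definition}

An \emph{$s$-parity} is a sum modulo two of at most $s$ variables. We write $\Par$ for the class of parities, the size of a parity being its number of variables. A \emph{basis} is a finite set $O$ of Boolean functions. We write $\Form(O)$ for the class of formulas with connectives in $O$. The size of a formula or circuit is its number of nodes.

\begin{definition}
A \emph{description scheme} $\cH$ assigns to every $n$ and every binary string a function $\{0,1\}^n\to\{0,1\}$. We write $\cH_n(H)$ for the set of functions assigned to strings of length at most $H$. Thus $|\cH_n(H)|<2^{H+1}$.
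\end{definition}

A scheme need not be computable. Circuits over a fixed basis form a scheme, in which size $\sigma$ corresponds to $O(\sigma\log(n+\sigma))$ bits. Programs for a fixed universal machine form another, with or without a time bound. A program that does not return a bit is taken to return $0$.

\subsection{Decision problems}

\begin{definition}
Let $\cC$ be $\Par$ or $\Form(O)$, let $\cH$ be a description scheme, and let $s,H$ be functions of $n$. The promise problem $\Learn(\cC,\cH,s,H)$ is the following.
\begin{itemize}
\item Input: a sample $S$ of $n$ examples over $n$ variables.
\item Positive: some member of $\cC$ of size at most $s(n)$ fits $S$.
\item Negative: $\agr(g,S)\le 0.51$ for all $g\in\cH_n(H(n))$.
\end{itemize}
\end{definition}

For circuits and programs, and the bounds $s,H$ of interest, the two cases are disjoint for large $n$. Our reductions guarantee the stated properties for every scheme.

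\begin{definition}
Let $h\ge3$ be odd and let $I=\{0,\dots,h\}^2$. A \emph{quadratic system of size $h$} is a set $\cQ\subseteq\F_2^{I}$ with at most $h$ elements. A \emph{solution} is a vector $(x_1,\dots,x_h)\in\F_2^h$ such that, with $x_0:=1$, we have $\sum_{(i,j)\in I}Q_{ij}x_ix_j=0$ for all $Q\in\cQ$.
\end{definition}

A clause $l_1\lor l_2\lor l_3$ is expressed by the equations $u=(1+l_1)(1+l_2)$ and $u(1+l_3)=0$, where $u$ is a new unknown. So a 3-CNF formula with $L$ variables and clauses in total gives a quadratic system of size $O(L)$ that is solvable exactly when the formula is satisfiable. By adding unused unknowns, we may assume that $h$ exceeds any given constant.

\section{Learning sparse parities with arbitrary hypotheses is $\NP$-hard}
\label{sec:main}

\subsection{What is done in \cite{BNR}}

Bordais, Neider and Roy prove that finding a smallest separating temporal formula is $\NP$-hard as soon as one binary operator may be used freely. For the logical operators, their examples are constant words, so that the problem is really a Boolean one. Their main tool is that a formula of size at most $2k$ mentions at most $k$ propositions. They apply it in two ways.

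\paragraph{Hitting sets.}
The variables of a fitting formula must meet the set of positions where any positive example differs from any negative one. A short formula therefore yields a small hitting set. This argument applies to all connectives. However, it cannot give more than a logarithmic gap, since the greedy algorithm approximates hitting sets within a logarithmic factor.

\paragraph{Linear systems.}
For the connective $\Leftrightarrow$, they reduce from Coset Weight~\cite{BMT}, the problem of finding a sparse solution of $Ax=b$ over $\F_2$. Each row of $A$ gives an example and $b$ gives the labels. A formula over $\{\neg,\Leftrightarrow\}$ computes an affine function, so a short fitting formula yields a sparse solution. The greedy algorithm does not limit this argument, but the argument fails once other connectives are allowed.

\medskip
Our reduction resembles the second construction but differs in what a hypothesis pays for. Instead of counting the variables it mentions, we count the information it must hold about a random key.

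\subsection{Our results}

The following statement contains all the hardness that we need.

\begin{theorem}
\label{thm:main}
Let $0<\eps<1$ and $c=\lceil 7/\eps\rceil$. There is a randomized algorithm with the following behaviour for all large enough $h$. It receives a quadratic system $\cQ$ of size $h$ and an integer $n$ with $h^{c(c+4)}\le n\le 2^h$. In time polynomial in $n$, it outputs a circuit sampling a distribution $\cD$ on $\{0,1\}^n\times\{0,1\}$, and a sample $S$ of $n$ examples from the support of $\cD$.
\begin{enumerate}[label=(\alph*)]
\item If $\cQ$ has a solution, then for all random choices some $h^{c+7}$-parity is correct on the whole support of $\cD$. Moreover, on this support, each variable of the parity has a negated copy among the variables, one variable is constantly $0$, and one is constantly $1$.
\item If $\cQ$ has no solution, then for every description scheme $\cH$, with probability at least $1-2^{-n^{1-\eps}}$, all $g\in\cH_n(n^{1-\eps})$ satisfy
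\[
\Pr_{(w,y)\sim\cD}[g(w)=y]\le\tfrac12+2^{-n^{1-\eps}}
\qquad\text{and}\qquad
\agr(g,S)\le\tfrac12+n^{-\eps/3}.
\]
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{cor:parity}
For all $0<\eps<1$ and all schemes $\cH$, the problem $\Learn(\Par,\cH,n^{\eps},n^{1-\eps})$ is $\NP$-hard.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} with $n$ the least power of two above both $h^{c(c+4)}$ and $h^{(c+7)/\eps}$. This number is polynomial in $h$, and it is at most $2^h$ for large $h$.
\end{proof}

The proof of Theorem~\ref{thm:main} has four steps.
\begin{enumerate}[label=\alph*)]
\item We consider examples whose label can be recovered by any solution of a certain linear system. We mask them with a random key, so that each such solution needs a definite number of key bits, its \emph{rank}. If all ranks are large, then every short hypothesis fails (Section~\ref{sec:recipe}).
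\item We build the linear system from $\cQ$. A solution of $\cQ$ gives a small rank, and otherwise all ranks are as large as possible (Section~\ref{sec:algebra}).
\item We rewrite the examples so that a solution of $\cQ$ gives a parity of few bits (Section~\ref{sec:tables}).
\item We choose the parameters and draw the sample (Section~\ref{sec:proof}).
\end{enumerate}

\subsection{Abstract recipe: masking a linear system}
\label{sec:recipe}

\begin{definition}
A \emph{masking system} consists of finite $\F_2$-vector spaces $\cR$ (keys), $\cU$ (seeds) and $V$, a subspace $N\subseteq V$, a vector $e\in V$, and a bilinear map $\star:\cR\times\cU\to V$.

For a key $R$, the distribution $\cD_R$ draws $U\in\cU$, $C\in N$ and $y\in\F_2$ uniformly and independently. It outputs the example $(U,W)$ with label $y$, where
\[
W=R\star U+C+ye.
\]
A \emph{decoder} is a linear form $\varphi:V\to\F_2$ that vanishes on $N$ and satisfies $\varphi(e)=1$. Its rank $\rk(\varphi)$ is the rank of the bilinear form $(R,U)\mapsto\varphi(R\star U)$. We let $Z=\sum_{\varphi}2^{-\rk(\varphi)}$, where the sum is over all decoders.
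\end{definition}

Every decoder recovers the label, since on the support of $\cD_R$ we have
\begin{equation}
\label{eq:decode}
y=\varphi(W)+\varphi(R\star U).
\end{equation}
To use this formula, one must know $\rk(\varphi)$ bits about $R$. The next lemma shows that non-linear hypotheses do no better, up to the sum over decoders. The computation is of the kind used for the inner-product extractor~\cite{CG} and for leakage-resilient secret sharing~\cite{BDIR}.

\begin{lemma}
\label{lem:mask}
For $g:\cU\times V\to\{0,1\}$, let $\cor_R(g)=2\Pr_{\cD_R}[g(U,W)=y]-1$. For a uniformly random key $R$, we have $\E_R[\cor_R(g)^2]\le Z$.
\end{lemma}
\begin{proof}
Write $(-1)^{g(U,W)}=\sum_{\alpha,\varphi}\hat g(\alpha,\varphi)(-1)^{\alpha(U)+\varphi(W)}$, where $\alpha$ and $\varphi$ range over the linear forms on $\cU$ and on $V$. By independence,
\[
\E_{\cD_R}\big[(-1)^{\alpha(U)+\varphi(W)+y}\big]
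=\E_U\big[(-1)^{\alpha(U)+\varphi(R\star U)}\big]\cdot
\E_C\big[(-1)^{\varphi(C)}\big]\cdot
\E_y\big[(-1)^{y(\varphi(e)+1)}\big].
\]
This product is $1$ if $\varphi$ is a decoder and $\alpha$ is the form $\alpha_{\varphi,R}:U\mapsto\varphi(R\star U)$. It is $0$ otherwise. Hence $\cor_R(g)=\sum_{\varphi}\hat g(\alpha_{\varphi,R},\varphi)$, with the sum over decoders. The Cauchy--Schwarz inequality gives
\[
\cor_R(g)^2\le Z\sum_{\varphi}2^{\rk(\varphi)}\,\hat g(\alpha_{\varphi,R},\varphi)^2 .
\]
For a fixed $\varphi$, the map $R\mapsto\alpha_{\varphi,R}$ is linear of rank $\rk(\varphi)$. It therefore takes each value with probability at most $2^{-\rk(\varphi)}$. Taking expectations, we get $\E_R[\cor_R(g)^2]\le Z\sum_{\varphi}\sum_{\alpha}\hat g(\alpha,\varphi)^2\le Z$.
\end{proof}

\begin{corollary}
\label{cor:mask}
Let $D\ge1$ and assume $Z\le2^{-8D}$. Fix at most $2^{D+1}$ functions $g:\cU\times V\to\{0,1\}$. With probability at least $1-2^{-4D}$ over $R$, all of them satisfy $\Pr_{\cD_R}[g(U,W)=y]\le\frac12+2^{-D}$.
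\end{corollary}
\begin{proof}
By Lemma~\ref{lem:mask} and Markov's inequality, a given $g$ has $|\cor_R(g)|>2^{-D}$ with probability at most $2^{-6D}$. Finally, $2^{D+1}\cdot2^{-6D}\le2^{-4D}$.
\end{proof}

Let us see what the recipe does to the linear systems of~\cite{BNR}.

\begin{example}
\label{ex:coset}
Consider $Ax=b$ with $l$ unknowns and $b\ne0$. Let $V=\F_2^l$, let $N$ consist of the sums of rows whose right-hand sides add up to $0$, and let $e$ be a row with right-hand side $1$. The decoders are exactly the forms $\langle x,\cdot\rangle$ with $Ax=b$. Put $\lambda=\lceil\log l\rceil+1$ and $\cR=\cU=(\F_2^{\lambda})^l$, and let $(R\star U)_i=\langle R_i,U_i\rangle$.

A solution of weight $j$ has rank $\lambda j$, and~\eqref{eq:decode} is then a $(\lambda+1)j$-parity. If all solutions have weight larger than an integer $j_0$, then $Z\le\sum_{j>j_0}l^j2^{-\lambda j}\le2^{-j_0}$. So every gap for Coset Weight carries over to arbitrary hypotheses, at the cost of a factor $O(\log l)$.
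\end{example}

Together with Song's theorem~\cite{Song}, this example leads to a second proof of Corollary~\ref{cor:parity}. We do not rely on it. The construction below is self-contained, and it allows $n$ to be exponentially larger than the parity, which Theorem~\ref{thm:exp} requires.

\subsection{Encoding a quadratic system}
\label{sec:algebra}

\paragraph{Overview of the reduction.}
We pack a solution of $\cQ$ into one element $\theta$ of a field with $2^h$ elements. Examples and keys are tuples of polynomials of high degree. The intended decoder evaluates them at $\theta$, so it needs only a few values of the key. The space $N$ is spanned by tuples that this decoder is sure to cancel, as in the Polly Cracker cryptosystem~\cite{FK}.

Conversely, a decoder whose rank is not full satisfies a linear recurrence. As in the decoding of BCH codes, it then splits into evaluations at the roots of the recurrence, and one root gives a solution of $\cQ$. Linearized quadratic systems are used to prove rank gaps in~\cite{KS,GRT}, and power sums are central to~\cite{OAI}.

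\paragraph{Formal definitions and proofs.}
Fix a system $\cQ$ of size $h$ and an integer $r\ge1$. Let $K=\F_2[z]/(p)$ with $p$ irreducible of degree $h$. Such a polynomial can be found in deterministic time polynomial in $h$~\cite{Shoup}. Let $\omega_1,\dots,\omega_h$ be a basis of $K$ over $\F_2$. The trace $\Tr:K\to\F_2$ is $\F_2$-linear and satisfies $\Tr(a^2)=\Tr(a)$. Since $h$ is odd, $\Tr(1)=1$. We write $K[t]_j$ for the space of polynomials of degree at most $j$.

\begin{definition}
\label{def:system}
Let $V=(K[t]_{2r})^I$. Let $e_{ij}\in V$ have the entry $1$ at position $(i,j)$ and $0$ elsewhere, and put $e=e_{00}$. Let $N$ be the $\F_2$-span of the following vectors:
\begin{enumerate}[label=(N\arabic*)]
\item $f\cdot(e_{i0}+e_{0i})$, for $1\le i\le h$ and $f\in K[t]_{2r}$;
\item $f\cdot\sum_{(i,j)\in I}Q_{ij}e_{ij}$, for $Q\in\cQ$ and $f\in K[t]_{2r}$;
\item $f\cdot\big(t\,e_{0j}+\sum_{i=1}^h\omega_ie_{ij}\big)$, for $0\le j\le h$ and $f\in K[t]_{2r-1}$;
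\item $(f^2+f)\cdot e_{ij}$, for $(i,j)\in I$ and $f\in K[t]_r$.
\end{enumerate}
With $\mu=3(h+1)^2$, let $\cR=(K[t]_r)^{\mu}$, $\cU=((K[t]_r)^I)^{\mu}$ and $R\star U=\sum_{u=1}^{\mu}R_uU_u$.
\end{definition}

Each of the four expressions is $\F_2$-linear in $f$. Letting $f$ range over an $\F_2$-basis thus gives a spanning set of $N$, in time polynomial in $h$ and $r$. A uniformly random combination of these vectors is uniform in $N$.

An example $(U,W)$ is a list of $\nu:=(\mu+1)(h+1)^2$ polynomials of degree at most $2r$. We denote them by $F_1,\dots,F_{\nu}$. We first treat the case where $\cQ$ is solvable.

\begin{lemma}
\label{lem:complete}
Assume that $\cQ$ has a solution, and let $R$ be a key. There are $\theta\in K$ and $\F_2$-linear forms $\lambda_1,\dots,\lambda_{\nu}:K\to\F_2$ such that $y=\sum_{v=1}^{\nu}\lambda_v(F_v(\theta))$ on the support of $\cD_R$.
\end{lemma}
\begin{proof}
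Let $x$ be a solution and put $\theta=\sum_{i=1}^h\omega_ix_i$. For $W\in V$, let $\ev(W)=\sum_{(i,j)\in I}x_ix_jW_{ij}(\theta)$. This map vanishes on (N1) because $x_ix_0=x_0x_i$, on (N2) because $x$ is a solution, and on (N3) because $\theta x_j=\sum_i\omega_ix_ix_j$. On (N4) it takes the value $x_ix_j(f(\theta)^2+f(\theta))$, whose trace is zero. Also, $\Tr(\ev(e))=\Tr(1)=1$. So $\Tr\circ\ev$ is a decoder, and~\eqref{eq:decode} reads
\[
y=\sum_{(i,j)\in I}x_ix_j\Big(\Tr\big(W_{ij}(\theta)\big)+\sum_{u=1}^{\mu}\Tr\big(R_u(\theta)\,(U_u)_{ij}(\theta)\big)\Big).
\]
As $x$ and $R$ are fixed, this has the required form.
\end{proof}

The next lemma gives the converse.

\begin{lemma}
\label{lem:sound}
If some decoder has rank less than $\dim_{\F_2}\cR=\mu h(r+1)$, then $\cQ$ has a solution.
\end{lemma}
\begin{proof}
Let $\varphi$ be such a decoder. There is a key $R\neq0$ with $\varphi(R\star U)=0$ for all $U$. Let $P\in K[t]_r$ be a non-zero entry of $R$. Taking seeds with a single non-zero entry, we get $\varphi(Pf\,e_{ij})=0$ for all $f\in K[t]_r$ and $(i,j)\in I$.

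\emph{Passing to $K$-linear forms.} A non-zero $K$-linear form $\Lambda:V\to K$ is onto, so $\Lambda\mapsto\Tr\circ\Lambda$ is injective. By counting, $\varphi=\Tr\circ\Lambda$ for some $\Lambda$. If $\varphi$ vanishes on a $K$-subspace, then so does $\Lambda$, since otherwise $\Lambda$ would map that subspace onto $K$. Put $\Lambda_{ij}(f)=\Lambda(fe_{ij})$. We have $\Lambda_{00}(1)\neq0$, and
\begin{align}
\Lambda_{i0}(f)&=\Lambda_{0i}(f) && (\deg f\le2r),\label{eq:sym}\\
\textstyle\sum_{(i,j)\in I}Q_{ij}\Lambda_{ij}(f)&=0 && (\deg f\le2r,\ Q\in\cQ),\label{eq:quad}\\
\textstyle\sum_{i=1}^h\omega_i\Lambda_{ij}(f)&=\Lambda_{0j}(tf) && (\deg f\le2r-1),\label{eq:shift}\\
\Lambda_{ij}(f^2)&=\Lambda_{ij}(f)^2 && (\deg f\le r),\label{eq:frob}\\
\Lambda_{ij}(Pf)&=0 && (\deg f\le r).\label{eq:rec}
\end{align}
Each identity except~\eqref{eq:frob} comes from a $K$-subspace on which $\varphi$ vanishes. For~\eqref{eq:frob}, apply (N4) to $af$ with $a\in K$:
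\[
\Tr\big(a^2\Lambda_{ij}(f^2)\big)=\Tr\big(a\Lambda_{ij}(f)\big)=\Tr\big(a^2\Lambda_{ij}(f)^2\big).
\]
Since $a^2$ ranges over all of $K$, the identity follows.

Now extend each $\Lambda_{ij}$ linearly to polynomials of degree at most $2r$ over the algebraic closure $\bar K$. The linear identities are preserved. So is~\eqref{eq:frob}, because $f=\sum_la_lt^l$ gives $\Lambda_{ij}(f^2)=\sum_la_l^2\Lambda_{ij}(t^{2l})=\sum_la_l^2\Lambda_{ij}(t^l)^2=\Lambda_{ij}(f)^2$.

\emph{Passing to a quotient.} Let $\rho=\deg P\le r$. We have $\rho\ge1$, as otherwise~\eqref{eq:rec} would give $\Lambda_{00}(1)=0$. By~\eqref{eq:rec}, the form $\Lambda_{ij}$ takes equal values on polynomials of degree at most $r+\rho$ that are congruent modulo $P$. It therefore induces a linear form on the algebra $B=\bar K[t]/(P)$. Every element of $B$ has a representative $f$ of degree less than $\rho$, and then $tf$ and $f^2$ have degree at most $r+\rho$. Hence \eqref{eq:sym}--\eqref{eq:frob} hold for all $f\in B$.

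Two consequences of~\eqref{eq:frob} are needed. If $f\in B$ is nilpotent, then $f^{2^l}=0$ for some $l$, so $\Lambda_{ij}(f)^{2^l}=0$ and $\Lambda_{ij}(f)=0$. If $f\in B$ is idempotent, then $\Lambda_{ij}(f)=\Lambda_{ij}(f)^2$, so $\Lambda_{ij}(f)\in\F_2$.

\emph{Extracting a solution.} By the Chinese remainder theorem, $1=\sum_{\theta}\eta_{\theta}$ in $B$, where $\theta$ ranges over the distinct roots of $P$, each $\eta_{\theta}$ is idempotent, and $(t-\theta)\eta_{\theta}$ is nilpotent. Since $\Lambda_{00}(1)\ne0$, some root $\theta$ has $\Lambda_{00}(\eta_{\theta})=1$. Put $M_{ij}=\Lambda_{ij}(\eta_{\theta})\in\F_2$ and $x_j=M_{0j}$, so that $x_0=1$. By~\eqref{eq:shift} and nilpotency,
\[
\sum_{i=1}^h\omega_iM_{ij}=\Lambda_{0j}(t\eta_{\theta})=\theta x_j\qquad(0\le j\le h).
\]
The case $j=0$, together with~\eqref{eq:sym}, gives $\theta=\sum_i\omega_ix_i$. Therefore $\sum_i\omega_i(M_{ij}+x_ix_j)=0$ for all $j$. The coefficients of this sum lie in $\F_2$ and the $\omega_i$ are independent over $\F_2$. So $M_{ij}=x_ix_j$ for $i\ge1$, and this also holds for $i=0$ by definition. Now~\eqref{eq:quad} with $f=\eta_{\theta}$ says that $x$ is a solution of $\cQ$.
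\end{proof}

\begin{corollary}
\label{cor:sound}
If $\cQ$ has no solution, then $Z\le2^{-8(2r+1)}$.
\end{corollary}
\begin{proof}
There are at most $|V|=2^{h(h+1)^2(2r+1)}$ decoders. By Lemma~\ref{lem:sound}, each has rank $3h(h+1)^2(r+1)$. Thus $Z\le2^{-h(h+1)^2(r+2)}$, and $h(h+1)^2\ge16$.
\end{proof}

\subsection{Evaluating a polynomial from few bits}
\label{sec:tables}

Lemma~\ref{lem:complete} already gives a short program, but that program reads the whole example. To get a sparse parity, we replace each polynomial by a table from which any of its values can be read off locally. The construction adapts the data structure of Kedlaya and Umans~\cite{KU}, with curves in place of residues modulo primes so that it is $\F_2$-linear. See also~\cite{BGKM}.

\begin{lemma}
\label{lem:table}
Let $d\ge2$ and $k\ge1$, and let $q\ge kdh$ be a power of two. There is a map $\Tab$ from $K[t]_{d^k-1}$ to strings of $q^{k+1}\log q$ bits, computable in time polynomial in $q^k$, with the following property. For every $\theta\in K$ and every $\F_2$-linear form $\lambda:K\to\F_2$, there is a set of at most $q\log q$ positions whose sum in $\Tab(F)$ equals $\lambda(F(\theta))$ for all $F$.
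\end{lemma}
\begin{proof}
For $a\in K$, let $\tilde a\in\F_2[z]$ be its representative of degree less than $h$. Write each $j<d^k$ in base $d$ as $j=\sum_{i<k}j_id^i$. To $F=\sum_ja_jt^j$ we associate
\[
\tilde F(z,t_0,\dots,t_{k-1})=\sum_j\tilde a_j(z)\,t_0^{j_0}\cdots t_{k-1}^{j_{k-1}}\ \in\ \F_2[z,t_0,\dots,t_{k-1}].
\]
The string $\Tab(F)$ lists the values of $\tilde F$ at all points of $\F_q^{k+1}$, each written in a fixed $\F_2$-basis of $\F_q$. It depends $\F_2$-linearly on $F$, and direct evaluation computes it in the stated time.

Given $\theta$, let $\theta_i\in\F_2[z]$ be the representative of $\theta^{d^i}$, and put
\[
G_F(z)=\tilde F\big(z,\theta_0(z),\dots,\theta_{k-1}(z)\big).
\]
The class of $G_F$ modulo $p$ is $F(\theta)$. The degree of $G_F$ is at most $(h-1)(1+k(d-1))<q$. The values $G_F(a)$ for $a\in\F_q$ are entries of the table, at $q$ places that depend only on $\theta$. If the $q\log q$ bits of these entries all vanish, then $G_F=0$, and so $\lambda(F(\theta))=0$. A linear form that vanishes on the common kernel of some linear forms is a linear combination of them. Hence $F\mapsto\lambda(F(\theta))$ is a sum of some of these bits.
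\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

\paragraph{Definition of the reduction.}
Let $k$ be the largest integer with $h^{(c+4)k}\le n$. The bounds on $n$ give $c\le k\le h/2$. Put
\[
d=h^c,\qquad D=d^k,\qquad r=(D-1)/2,
\]
where $r$ is an integer because $h$ is odd. Let $q$ be the least power of two with $q\ge kdh$, so that $q\le h^{c+2}$. We use the masking system of Definition~\ref{def:system}. Since $\nu\le4(h+1)^4$, for large $h$ we have
\begin{equation}
\label{eq:size}
4\nu q\log q\le h^{c+7}.
\end{equation}

We encode an example $(U,W)=(F_1,\dots,F_{\nu})$ as follows. We write $\Tab(F_1),\dots,\Tab(F_{\nu})$, then the bitwise complement of these tables, then a one, and then zeros up to length $n$. There is room for this, with at least one final zero. Indeed, by~\eqref{eq:size} and $2k\ge2c\ge c+7$,
\[
2\nu q^{k+1}\log q+2\le h^{c+7}q^k\le h^{c+7+(c+2)k}\le h^{(c+4)k}\le n .
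\]

The algorithm draws one uniformly random key $R$. The distribution $\cD$ is $\cD_R$ with its examples encoded in this way. The sample $S$ consists of $n$ independent draws from $\cD$. As $h$, $r$ and $q^k$ are at most $n$, both $S$ and a circuit sampling $\cD$ can be produced in time polynomial in $n$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume that $\cQ$ has a solution. By Lemma~\ref{lem:complete}, the label equals $\sum_v\lambda_v(F_v(\theta))$. By Lemma~\ref{lem:table}, this is a parity of at most $\nu q\log q\le h^{c+7}$ bits of the tables. The encoding supplies the negated copies and the constants. This proves~(a).

Assume now that $\cQ$ has no solution, and put $H=n^{1-\eps}$. We have $n<h^{(c+4)(k+1)}$ and $k\ge c$, so
\[
\frac{\log D}{\log n}\ge\frac{ck}{(c+4)(k+1)}\ge\frac{c^2}{(c+4)(c+1)}\ge1-\frac5c\ge1-\eps .
\]
Thus $H\le D$. By Corollary~\ref{cor:sound}, $Z\le2^{-8D}$. The encoding does not depend on $R$. Composing it with the members of $\cH_n(H)$ therefore gives a fixed family of at most $2^{D+1}$ functions on $\cU\times V$. By Corollary~\ref{cor:mask}, except with probability $2^{-4D}$, every $g\in\cH_n(H)$ is correct on $\cD$ with probability at most $\frac12+2^{-D}\le\frac12+2^{-H}$.

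Fix a key for which this holds. For large $h$ we have $2^{-H}\le\frac12n^{-\eps/3}$. By Hoeffding's inequality, a given $g\in\cH_n(H)$ then has $\agr(g,S)>\frac12+n^{-\eps/3}$ with probability at most $\exp(-\frac12n^{1-2\eps/3})$. The total probability of failure is at most
\[
2^{-4D}+2^{H+1}\exp\big(-\tfrac12n^{1-2\eps/3}\big),
\]
which is at most $2^{-H}$ for large $h$. This proves~(b).
\end{proof}

\section{Learning formulas, circuits and programs}
\label{sec:consequences}

\subsection{With a non-simple basis}

Recall that a basis is simple if all its members are conjunctions or constants, or all are disjunctions or constants, or all depend on at most one argument. Here a conjunction or disjunction may ignore some of its arguments.

\begin{theorem}
\label{thm:basis}
Let $O$ be a non-simple basis. For all $0<\eps<1$ and all schemes $\cH$, the problem $\Learn(\Form(O),\cH,n^{\eps},n^{1-\eps})$ is $\NP$-hard.
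\end{theorem}

It is enough to express the parity of Theorem~\ref{thm:main} by a small formula over $O$.

\begin{lemma}
\label{lem:basis}
For every non-simple basis $O$ there is a constant $\kappa_O$ such that, for all $s\ge2$, every $s$-parity is computed by a formula of size at most $s^{\kappa_O}$ with connectives in $O$ and with literals and constants at the leaves.
\end{lemma}
\begin{proof}
By Post's classification~\cite{Post}, exactly seven sets of Boolean functions are closed under composition and contain the projections and both constants. They are generated, together with the constants, by $\emptyset$, $\{\neg\}$, $\{\land\}$, $\{\lor\}$, $\{\oplus\}$, $\{\land,\lor\}$ and $\{\land,\neg\}$. A non-simple basis is contained in none of the first four. So $O\cup\{0,1\}$ defines $\oplus$, or it defines both $\land$ and $\lor$.

An $s$-parity has a formula of depth $\lceil\log s\rceil$ over $\oplus$. It also has one of depth $2\lceil\log s\rceil$ over $\land$, $\lor$ and literals, obtained by building the parity and its negation together from those of the two halves. Replace each gate by a fixed formula over $O\cup\{0,1\}$. The result has bounded arity and depth $O(\log s)$, and hence size $s^{O(1)}$.
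\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:basis}]
Apply Theorem~\ref{thm:main} with $n$ the least power of two above both $h^{c(c+4)}$ and $h^{(c+7)\kappa_O/\eps}$. If $\cQ$ has a solution, take the formula of Lemma~\ref{lem:basis} with $s=h^{c+7}$. Replace its negative literals and constants by the variables provided in item~(a). This gives a fitting member of $\Form(O)$ of size at most $n^{\eps}$. The other case is item~(b).
\end{proof}

We can now exclude Occam algorithms.

\begin{corollary}
\label{cor:occam}
Let $O$ be a non-simple basis and let $O'$ be any basis. Let $\kappa,\alpha,\beta\ge0$ with $\alpha+\beta<1$. Unless $\NP=\RP$, no randomized polynomial-time algorithm does the following. Given a sample of $m$ examples over $n$ variables whose smallest fitting formula over $O$ has size $\opt$, it returns with probability at least $2/3$ a fitting circuit over $O'$ of size $O(\opt^{\kappa}n^{\alpha}m^{\beta})$.
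\end{corollary}
\begin{proof}
Choose $\eps>0$ with $\kappa\eps+\alpha+\beta<1-\eps$, and let $\cH$ be the scheme of circuits over $O'$. Run the algorithm, within its time bound, on an instance of $\Learn(\Form(O),\cH,n^{\eps},n^{1-\eps})$. Accept if the output fits the sample and has a description of at most $n^{1-\eps}$ bits. A negative instance is never accepted. On a positive instance, a successful run gives a description of $O(n^{\kappa\eps+\alpha+\beta}\log n)$ bits, so for large $n$ we accept with probability at least $2/3$. We conclude with Theorem~\ref{thm:basis}.
\end{proof}

Formulas are circuits, so the corollary covers both the minimization of formulas and that of circuits. The condition $\alpha+\beta<1$ cannot be relaxed to $\alpha+\beta\le1$. Indeed, a sample without contradictory labels has a decision tree with at most $m$ leaves, found by splitting on any non-constant variable. This tree gives a formula of size $O(m)$ over $\{\land,\lor,\neg\}$.

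\subsection{With a simple basis}

The remaining bases are handled by Haussler's greedy method~\cite{Haussler}, as already noted in~\cite{tC}. We recall the argument to complete the classification.

\begin{proposition}
If $O$ is simple, then a smallest fitting formula or circuit over $O$ can be approximated within a factor $O(\log m)$ in polynomial time.
\end{proposition}
\begin{proof}
Every constant or literal definable over $O$ has a formula of bounded size, and we try these first. This settles the case of functions of at most one argument. By duality, it remains to treat conjunctions, when the optimum computes a conjunction of $j\ge2$ variables. Then $j\le\opt$, and $O$ contains a conjunction of at least two of its arguments.

Among the variables that are true in all positive examples, we must hit the set of false variables of each negative example. The greedy algorithm does so with at most $j(1+\ln m)$ variables. Each of them is conjoined to the current formula by one gate, which receives that formula at one relevant argument and the new variable at all the others.
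\end{proof}

Thus, if $\NP\ne\RP$, formulas or circuits over $O$ have an Occam algorithm if and only if $O$ is simple.

\subsection{With programs as hypotheses}

An $s$-parity is computed by a polynomial-time program of $O(s\log n)$ bits. Theorem~\ref{thm:main}, applied with $\eps/2$, therefore gives the following strengthening of the hardness of learning programs in~\cite{Hir}.

\begin{corollary}
For every $0<\eps<1/2$, given a circuit that samples labelled examples of length $n$, it is $\NP$-hard to distinguish the following cases.
\begin{itemize}
\item Some polynomial-time program of at most $n^{\eps}$ bits, which computes a linear function, is always correct.
\item Every program of at most $n^{1-\eps}$ bits, whatever its running time, is correct with probability at most $\frac12+2^{-n^{1-\eps}}$.
\end{itemize}
The same holds for an explicit sample of $n$ examples, with agreement at most $\frac12+n^{-\eps/6}$ in the second case.
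\end{corollary}

The hardness also applies to learning from random examples.

\begin{corollary}
Let $\kappa\ge1$ and $0<\eps<1$, and let $\cH$ be a scheme whose descriptions can be evaluated in polynomial time. Unless $\NP=\RP$, no polynomial-time algorithm does the following. Given $n$, $s$ and random examples from an arbitrary distribution on $\{0,1\}^n$, labelled by an $s$-parity, it outputs with probability at least $2/3$ a description of at most $s^{\kappa}n^{1-\eps}$ bits whose error is below $0.49$.
\end{corollary}
\begin{proof}
Let $\eps'=\eps/(\kappa+1)$, and take an instance $S$ of $\Learn(\Par,\cH,n^{\eps'},n^{1-\eps'})$. Run the algorithm on the uniform distribution over $S$, with $s=\lfloor n^{\eps'}\rfloor$. Accept if the output has at most $n^{1-\eps'}$ bits and agreement above $0.51$. Since $s^{\kappa}n^{1-\eps}\le n^{1-\eps'}$, this decides the problem, and Corollary~\ref{cor:parity} applies.
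\end{proof}

\subsection{With a subexponential assumption}

So far, $n$ has been polynomial in $h$. Taking it larger leaves the size of the parity unchanged, and the gap becomes exponential.

\begin{theorem}
\label{thm:exp}
Assume that, for some $0<\delta<1$, no bounded-error randomized algorithm decides 3-SAT in time $2^{O(L^{\delta})}$, where $L$ is the number of variables and clauses. Let $\cC$ be $\Par$, or $\Form(O)$ with $O$ non-simple. For every $0<\eps<1$ there is $\kappa$ such that, for every scheme $\cH$, the problem $\Learn(\cC,\cH,(\log n)^{\kappa},n^{1-\eps})$ has no bounded-error polynomial-time algorithm.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:main} with $n=2^{\lceil h^{\delta}\rceil}$, which lies in the permitted range for large $h$. The parity has at most $h^{c+7}\le(\log n)^{(c+7)/\delta}$ variables. As in the proof of Theorem~\ref{thm:basis}, it gives a formula over $O$ of size at most $(\log n)^{\kappa_O(c+7)/\delta}$. A polynomial-time algorithm would thus decide 3-SAT in time $n^{O(1)}=2^{O(L^{\delta})}$.
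\end{proof}

\section{Conclusion and future work}

We have shown that, unless $\NP=\RP$, no choice of language allows one to efficiently compress a sample explained by a sparse parity into $n^{1-\eps}$ bits. This rules out Occam algorithms for programs, and for formulas and circuits over every non-simple basis.

Our hypotheses are shorter than a single example, and the result depends on this: parities can be learned with hypotheses of $n$ bits. In particular, we do not prove that learning circuits with hypotheses of arbitrary polynomial size is $\NP$-hard, which faces known barriers~\cite{ABX}. Nor do we reach the larger factor for programs that would give a worst-case to average-case reduction for $\NP$~\cite{Hir}. Two questions seem closer at hand. One is whether a comparable gap against arbitrary hypotheses holds when the target is a small DNF formula or a decision list. The other is whether the reduction can be made deterministic when the hypotheses are formulas.

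\end{document}
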